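\documentclass[reqno, 11pt]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hL}{\widehat{\Lambda}}

\title[A counting lemma for Ramanujan complexes]{An inverse theorem and a counting lemma \\ for Ramanujan complexes}
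\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A sparse counting lemma says that a subgraph of a pseudorandom host
  graph has the same clique densities as any dense graph with the same
  cuts. The published results of this kind need hosts of polynomially
  large degree.

  We determine what happens in the best known clique-rich hosts of
  bounded degree, the Ramanujan complexes, and more generally in finite
  quotients of thick Bruhat--Tits buildings. For cliques of well-separated
  types, we prove an inverse theorem: a function that affects the clique
  count correlates with a matrix coefficient of a flat vector bundle of
  bounded rank. It follows that the counting lemma holds in a finite cover
  of the host if and only if the cover kills all low-dimensional
  orthogonal representations of the fundamental group.

  The proof builds an almost flat bundle from local singular vectors,
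  corrects it to a flat one, and then compares the subgraph with an
  invariant dense model.
\end{abstract}

\maketitle

\section{Introduction}

The counting lemma for dense graphs states that two graphs which are close
in the cut norm contain about the same number of copies of $K_k$. Many
applications need a sparse version, in which one of the two graphs lives
inside a sparse pseudorandom host and the other is a dense model for it.
Dense models exist as soon as the host is a good expander. The difficulty
is to show that they predict the number of cliques.

This has been done for random hosts by Conlon, Gowers, Samotij, and
Schacht~\cite{CGSS14}, and for jumbled hosts and hosts obeying a linear
forms condition by Conlon, Fox, and Zhao~\cite{CFZ14,CFZ15}. There are also
counting lemmas for odd cycles in graphs with few even
cycles~\cite{CFSZ21,Zha26}; see Conlon's survey~\cite{Con26}. In all of
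these results a host on $N$ vertices has degree at least a power of $N$. For
triangles in a random host, the counting lemma is false below degree
$\sqrt N$.

High-dimensional expanders, such as the Ramanujan complexes of Lubotzky,
Samuels, and Vishne~\cite{LSV05}, are excellent expanders of \emph{bounded}
degree in which every edge lies in many cliques. This leads to a basic
question, which we have not seen formally posed: does the counting lemma
hold in these hosts, and if not, what does control the number of cliques in a
subgraph?

We answer this question for quotients $X = \Lambda \backslash \cB$ of
Bruhat--Tits buildings. Cuts are not enough in general. They must be
supplemented by functions $\ang{u(x),v(z)}$, where $u$ and $v$ are sections
of the vector bundle attached to a representation $\Lambda \to O(r)$ with
$r$ bounded. Our inverse theorem says that there are no other obstructions.
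The counting lemma therefore becomes true when cuts are measured in a cover
of $X$ on which these bundles are trivial, and we show that it is false in
the other covers. As a special case, we obtain hosts of bounded degree for
which no cover is needed.

The closest earlier work concerns agreement tests. Dikstein and
Dinur~\cite{DD24}, and Bafna and Minzer~\cite{BM24}, found that small covers
obstruct these tests, and the idea of stating the conclusion on a cover comes
from~\cite{DD24}. Complexes without small covers were then constructed from
the congruence subgroup property~\cite{BLM24,DDL24}, following Chapman and
Lubotzky~\cite{CL23}. In that setting the relevant symmetries are
permutations of a short list. A dense model can have continuous symmetries,
so we have to work with $O(r)$, and covers of bounded degree do not suffice
(Example~\ref{ex:circle}). A recent preprint~\cite{CC26} proves counting and
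concentration results for subhypergraphs of local spectral expanders. The
counting lemma considered here cannot follow from local spectral expansion
alone, since it holds for some quotients of a building and fails for other
quotients of the same building.

Our results have two restrictions. The residue field must be large, and the
types of the vertices of the clique must not be too close in the Coxeter
diagram. When the dimension is large, the second condition holds for almost
all $k$-tuples of types. We do not treat hypergraph regularity.

\medskip

The results are stated in \S\ref{sec:def}. We record the expansion
properties of $X$ in \S\ref{sec:mix}, and show in \S\ref{sec:stab} that an
almost flat connection is close to a flat one. This gives the inverse theorem
in \S\ref{sec:inv}. We construct dense models in \S\ref{sec:model}, deduce
the counting lemma and its converse in \S\ref{sec:count}, and produce the
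covers in \S\ref{sec:covers}.

\section{Definitions and results} \label{sec:def}

\subsection*{Notation} \emph{Buildings.}
Let $G$ be an absolutely almost simple group over a non-archimedean local
field $K$ whose residue field has $q$ elements. Let $\cB$ be its
Bruhat--Tits building, of dimension $n$. We use the following standard facts
(see~\cite{AB08}). The complex $\cB$ is a flag complex. Each maximal face, or
\emph{chamber}, has one vertex of each of $n+1$ \emph{types}, and the types
are the nodes of a connected Coxeter diagram. A face of codimension one lies
in at least $q+1$ chambers. The links of nonempty faces are finite spherical
buildings. The type-preserving automorphisms act transitively on chambers.

\noindent
\emph{Asymptotics.} The symbol $o(1)$ refers to the limit $q \to \infty$
with $n$, $k$ and $\e$ fixed. It is uniform in all other data, and in
particular in the size of the quotient.

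\noindent
\emph{Norms.} We write $\abs{\cdot}$ for the Euclidean norm,
$\norm{\cdot}$ for the Hilbert--Schmidt norm, and $\norm{\cdot}_2$ for the
root mean square of a random scalar, vector or matrix.

\begin{definition}[Quotients and covers]
  A \emph{quotient} is a complex $X = \Lambda\backslash\cB$, where $\Lambda$
  is the image in $\operatorname{Aut}(\cB)$ of a discrete cocompact subgroup
  of $G(K)$, the group $\Lambda$ preserves types, and each nontrivial element
  of $\Lambda$ moves each vertex to graph distance at least $4$. A
  \emph{cover} of $X$ is a quotient $\hX = \hL\backslash\cB$ with $\hL$ normal
  of finite index in $\Lambda$.
\end{definition}

A quotient is a finite flag complex with the same links as $\cB$, so its
degrees are bounded in terms of $\cB$. The partite Ramanujan complexes of
\cite{LSV05} of large level are examples, with $G = \operatorname{PGL}_{n+1}$
and $K = \FF_q((t))$.

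Let $k \geq 3$, and fix types $a_1, \dots, a_k$ that are \emph{separated},
meaning that their pairwise distances in the Coxeter diagram are at least
$14$. Let $V_i$ be the set of vertices of $X$ of type $a_i$, and let $E_{ij}$
be the set of edges between $V_i$ and $V_j$. The resulting $k$-partite graph
is our host. Throughout, $x_i$ is the vertex of type $a_i$ in a uniformly
random chamber, so that $(x_1, \dots, x_k)$ is a uniformly random copy of
$K_k$ in the host. For a family $f = (f_{ij})_{i<j}$ of functions
$f_{ij} \colon E_{ij} \to \RR$, put
\[
  t_X(f) = \EE\Bigl[\prod_{i<j} f_{ij}(x_i,x_j)\Bigr].
\]
If $f$ is the indicator of a subgraph, this is the proportion of the copies
of $K_k$ that it contains.

\begin{definition}[Flat functions]
  Let $\rho \colon \Lambda \to O(r)$ be a homomorphism. An $\RR^r$-valued
  function $u$ on the vertices of $\cB$ of a given type is
  \emph{$\rho$-equivariant} if $u(\gamma x) = \rho(\gamma)u(x)$ for all
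  $\gamma \in \Lambda$. A \emph{flat function of rank $r$} on $E_{ij}$ is a
  function
  \[
    \varphi(x,z) = \ang{u(\tilde x), v(\tilde z)},
  \]
  where $u$ and $v$ are equivariant for the same $\rho$, we have
  $\abs{u}, \abs{v} \leq 1$ everywhere, and $\tilde x \tilde z$ is any lift of
  the edge $xz$ to $\cB$.
\end{definition}

\begin{example}
  When $r = 1$ and $\rho$ is trivial, flat functions are the products
  $u(x)v(z)$ that define the cut norm. When $r = 1$ and $\rho$ is nontrivial,
  they include the edge signings that define the corresponding double cover.
  Such a signing has product $1$ around every triangle.
\end{example}

Our first result identifies the functions that can affect a clique count.

\begin{theorem}[Inverse theorem] \label{thm:inverse}
  Let $0 < \e \leq 1$, and let $q$ be sufficiently large in terms of $n$, $k$
  and $\e$. Let $X$ be any quotient, and suppose that
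  $f_{ij} \colon E_{ij} \to [-1,1]$ satisfy $\abs{t_X(f)} \geq \e$. Then for
  each $i<j$ there is a flat function $\varphi$ on $E_{ij}$ of rank at most
  $2/\e^2$ with
  \[
    \EE[f_{ij}(x_i,x_j)\varphi(x_i,x_j)] \geq \e^3/2.
  \]
\end{theorem}

Now let $\hX$ be a cover of $X$, with parts $\hV_i$. We regard functions on
$X$ as functions on $\hX$. Let $(x_1, \dots, x_k)$ be a random clique of
$\hX$, and let $z_i \in \hV_i$ be \emph{independent} uniform vertices. For
dense weighted graphs $g_{ij} \colon \hV_i \times \hV_j \to [0,1]$, put
$t(g) = \EE[\prod_{i<j} g_{ij}(z_i,z_j)]$ and
\[
  d_\square(f_{ij},g_{ij}) = \max_{A \subseteq \hV_i,\ B \subseteq \hV_j}
  \bigl\lvert \EE[f_{ij}(x_i,x_j)1_A(x_i)1_B(x_j)]
  - \EE[g_{ij}(z_i,z_j)1_A(z_i)1_B(z_j)] \bigr\rvert .
\]
This is the usual cut distance between a sparse graph, normalized by the
density of its host, and a dense one.

\begin{theorem}[Counting lemma and converse] \label{thm:count}
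  Let $0 < \e \leq 1$, and let $q$ be sufficiently large in terms of $n$, $k$
  and $\e$. Let $X$ be any quotient and $\hX$ any cover of it. Below, all
  $f_{ij} \colon E_{ij} \to [0,1]$ are functions on $X$, and
  $g_{ij} \colon \hV_i \times \hV_j \to [0,1]$.
  \begin{enumerate}
  \item[(a)] For every $f$ there is a $g$ with
    $d_\square(f_{ij},g_{ij}) \leq \e$ for all $i<j$.
  \item[(b)] Suppose that every homomorphism $\Lambda \to O(r)$ with
    $r \leq 2k^4/\e^2$ is trivial on $\hL$. Then, for all $f$ and $g$,
    \begin{equation} \label{eq:count}
      \abs{t_X(f) - t(g)} \leq \sum_{i<j} d_\square(f_{ij},g_{ij}) + \e.
    \end{equation}
  \item[(c)] Suppose that some homomorphism $\Lambda \to O(r)$ is nontrivial
    on $\hL$. Then there are $f$ and $g$ with
    $d_\square(f_{ij},g_{ij}) = O_n(q^{-1/2})$ for all $i<j$, but
    $t_X(f) \leq t(g) - 1/(8r^2)$.
  \end{enumerate}
\end{theorem}

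Apart from the additive $\e$, inequality \eqref{eq:count} is exactly the dense
counting lemma. Parts (b) and (c) show that, as $q \to \infty$, the best
additive error lies between two fixed negative powers of the least dimension
of a representation that survives in the cover. The hypothesis of (b) can be
met.

\begin{corollary} \label{cor:covers}
  Let $k \geq 3$ and $0 < \e \leq 1$.
  \begin{enumerate}
  \item[(a)] Suppose that $K$ has positive characteristic, or that
    $n \geq 2k^4/\e^2$. If $q$ is sufficiently large in terms of $n$, $k$ and
    $\e$, then every quotient has a cover in which \eqref{eq:count} holds for
    all $f$ and $g$.
  \item[(b)] There is an $n$ with the following property. For every
    sufficiently large prime $q$, some building of dimension $n$ over $\QQ_q$
    has $k$ separated types and arbitrarily large quotients $X$ for which
    \eqref{eq:count} holds for all $f$ and $g$ with $\hX = X$.
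  \end{enumerate}
\end{corollary}

\section{Mixing lemma} \label{sec:mix}

For a set $I$ of types, let $x_I$ be the face of type $I$ in the random
chamber. When equivariant functions appear, we lift the chamber to $\cB$.
Conditioning on a nonempty face then means averaging over the chambers of
$\cB$ that contain it. Unconditional expectations are only taken of
$\Lambda$-invariant quantities, so the choice of lift does not matter.

The next lemma is a form of Oppenheim's trickling down
theorem~\cite{Opp18}, which refines the method of Garland~\cite{Gar73}. We
include the proof because we need a twisted version.

\begin{lemma} \label{lem:mix}
  There is a $\lambda = O_n(q^{-1/2})$ such that every quotient has the
  following properties.
  \begin{enumerate}
  \item[(a)] Let $I, I', I''$ be disjoint sets of types, and condition on any
    value of $x_{I''}$. Every function $\Phi$ of $x_I$ with values in a
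    Euclidean space satisfies
    $\norm{\EE[\Phi \vert x_{I'}] - \EE[\Phi]}_2 \leq \lambda \norm{\Phi}_2$.
  \item[(b)] If $\rho \colon \Lambda \to O(r)$ has no nonzero invariant
    vector, and $u$ and $v$ are $\rho$-equivariant, then
    $\abs{\EE\ang{u(x_i),v(x_j)}} \leq \lambda\norm{u}_2\norm{v}_2$ for
    $i \neq j$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\kappa_m$ be the largest correlation between functions of two vertices
  of distinct types, conditional on a face that omits exactly $m$ types,
  including these two. The same bound holds for vector-valued functions,
  coordinate by coordinate. The graph on two types in any link is connected,
  so $\kappa_m < 1$. A link of rank two is complete bipartite, or is the
  incidence graph of a projective plane or a generalized quadrangle with
  parameters at least $q$. The eigenvalues of these graphs give
  $\kappa_2 \leq \sqrt{2/q}$.

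  Let $m \geq 3$, and let $\Phi$ and $\Psi$ attain $\kappa_m$, with mean zero
  and variance one. Let $w$ be the vertex of a third omitted type. Then
  $s = \norm{\EE[\Phi \vert w]}_2$ and $t = \norm{\EE[\Psi \vert w]}_2$ are at
  most $\kappa_m$. Conditioning on $w$ gives
  \[
    \kappa_m \leq st + \kappa_{m-1}\sqrt{(1-s^2)(1-t^2)}
    \leq st + \kappa_{m-1}(1-st)
    \leq \kappa_m^2 + \kappa_{m-1}(1-\kappa_m^2).
  \]
  Subtracting $\kappa_m^2$ and dividing by $1-\kappa_m$, we get
  $\kappa_m \leq 2\kappa_{m-1}$. So every $\kappa_m$ is at most
  $\kappa := 2^n\sqrt{2/q}$.

  If $\abs{I} = 1$, then revealing the vertices of $x_{I'}$ one at a time
  proves (a) with constant $(n+1)\kappa$. By taking adjoints, the same holds
  when $\abs{I'} = 1$. Revealing vertices one at a time again proves (a) with
  $\lambda = (n+1)^2\kappa$.

  For (b), let $\kappa'$ be the maximum of $\EE\ang{u,v}$ over all pairs of
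  distinct types and all equivariant $u,v$ with
  $\norm{u}_2 = \norm{v}_2 = 1$. If $\kappa' = 1$, then $u$ and $v$ agree along
  every edge of a connected subgraph of $\cB$, and their common value is a
  nonzero invariant vector. So $\kappa' < 1$. The functions $\EE[u \vert w]$
  and $\EE[v \vert w]$ are equivariant, and hence have norm at most $\kappa'$.
  The computation above now gives $\kappa' \leq 2\kappa_n \leq \lambda$.
\end{proof}

\section{Stability theorem} \label{sec:stab}

Fix disjoint nonempty sets of types $J_1, \dots, J_{13}$. For a chamber $C$,
let $y_s(C)$ be its face of type $J_s$. Let $Y$ be the complex whose maximal
faces are the sets $\{y_1(C), \dots, y_{13}(C)\}$, where $C$ runs over the
chambers of $X$. We call $s$ the \emph{index} of the vertex $y_s(C)$. Define
$\widetilde Y$ in the same way from $\cB$. In this section, $(u,v,w,t)$ denotes
four distinct vertices, in random order, chosen uniformly from a random
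maximal face of $Y$.

A \emph{connection} assigns a matrix $U_{uv} \in O(r)$ to each oriented edge,
with $U_{vu} = U_{uv}^{-1}$. Its \emph{curvature} and \emph{energy} are
\[
  c(u,v,w) = \norm{U_{uv}U_{vw} - U_{uw}}^2, \qquad \cE(U) = \EE[c(u,v,w)].
\]
The curvature is symmetric in its three arguments and is at most $4r$. The
connection is \emph{flat} if its curvature vanishes.

\begin{theorem} \label{thm:stab}
  If $\cE(U)$ and $r\lambda^2$ are sufficiently small in terms of $n$, then
  there are a homomorphism $\rho \colon \Lambda \to O(r)$ and matrices
  $g_v \in O(r)$, indexed by the vertices of $\widetilde Y$, such that
  $g_{\gamma v} = \rho(\gamma)g_v$ and
  \[
    \EE\norm{U_{uv} - g_u^{-1}g_v}^2 = O(r\,\cE(U)).
  \]
\end{theorem}

We first treat links and flat connections. The argument is Gromov's cone
method~\cite{Gro10}, which was applied to spherical buildings
in~\cite{LMM16}.

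\begin{lemma} \label{lem:cone}
  \begin{enumerate}
  \item[(a)] Every flat connection on $\widetilde Y$ has the form
    $U_{vw} = g_v^{-1}g_w$.
  \item[(b)] There is a $C_0 = C_0(n)$ with the following property. For every
    connection on $Y$ and every vertex $u$, there are $g_v \in O(r)$, indexed
    by the neighbors of $u$, with
    \[
      \EE\bigl[\norm{g_vU_{vw} - g_w}^2 \big\vert u\bigr]
      \leq C_0\,\EE[c(v,w,t) \vert u].
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  We work in the building $\cB$ for (a), and in the spherical building which
  is the link of the face $u$ for (b). In the latter case we relabel the twelve
  remaining indices to start from $1$. Write $U(v,w) = U_{vw}$ and
  $U(v,v) = I$. Let $D(C)$ be the maximum of $\sqrt{c}$ over the triangles in
  the chamber $C$.

  If two chambers $C, C'$ share the vertex $y_s$, put
  $\tau_s(C,C') = U(y_1(C),y_s)\,U(y_s,y_1(C'))$. If they also share $y_{s'}$,
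  then $\norm{\tau_s - \tau_{s'}} \leq D(C) + D(C')$. For adjacent chambers, let
  $\tau = \tau_s$ with $s$ the least shared index, and extend $\tau$
  multiplicatively to galleries. If all chambers of a gallery
  $P = (C_1, \dots, C_m)$ share $y_s$, then the product of the $\tau_s$
  telescopes, and so
  \begin{equation} \label{eq:telescope}
    \norm{\tau(P) - \tau_s(C_1,C_m)} \leq 2\sum_i D(C_i).
  \end{equation}

  Every closed gallery can be reduced to a trivial one by moves which replace
  a subgallery inside a residue of rank at most two by another with the same
  ends. Indeed, the type of a nontrivial closed gallery is not a reduced word.
  By Tits' solution of the word problem, braid moves transform it into a word
  with two equal adjacent letters. These moves lift to galleries, and the
  gallery can then be shortened (see~\cite{AB08}). The length never increases,
  and the number of moves is bounded in terms of $n$ and the initial length.
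  The chambers of a residue of rank at most two share some $y_s$. Hence
  \eqref{eq:telescope} shows that, for a closed gallery $P$, the norm
  $\norm{\tau(P) - I}$ is at most a sum of terms $D(C)$. The chambers that occur
  do not depend on $U$, and their number is bounded in terms of $n$ and the
  length of $P$.

  Fix a base chamber. For each vertex $v$, choose a chamber $C_v$ containing
  it and a minimal gallery $P_v$ from the base chamber to $C_v$. Set
  $g_v = \tau(P_v)\,U(y_1(C_v),v)$. Given an edge $vw$, choose a chamber $C$
  containing it. Form a closed gallery from $P_v$, a minimal gallery from $C_v$
  to $C$ through chambers containing $v$, a minimal gallery from $C$ to $C_w$
  through chambers containing $w$, and the reverse of $P_w$. Applying
  \eqref{eq:telescope} to the two middle pieces, and the previous paragraph to
  the whole gallery, we obtain
  \begin{equation} \label{eq:cone}
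    \norm{g_vU_{vw} - g_w} \leq \sum_{C' \in \mathcal L(v,w)} D(C'),
  \end{equation}
  where $\mathcal L(v,w)$ is a finite list of chambers that does not depend on
  $U$. This proves (a).

  In case (b), minimal galleries have length $O_n(1)$, so each list has length
  $O_n(1)$. Translate all the choices by a uniformly random type-preserving
  automorphism of the link. Each chamber in each list becomes uniformly
  distributed, and the distribution of the edge $vw$ is unchanged. Now square
  \eqref{eq:cone}, average, and use
  $\EE[D^2] \leq \binom{12}{3}\EE[c(v,w,t) \vert u]$.
\end{proof}

We need two consequences of Lemma~\ref{lem:mix}(a). First, condition on
$(u,v)$. If $\lambda \leq 1/10$, then every vector-valued function $\Phi$
satisfies
\begin{equation} \label{eq:tenth}
  \norm{\EE[\Phi(t) \vert w] - \EE[\Phi(t)]}_2
  \leq \tfrac{1}{10}\norm{\Phi(t) - \EE[\Phi(t)]}_2.
\end{equation}
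To see this, note that eleven indices remain. On functions of mean zero that
depend only on the index, the averaging operator is multiplication by $-1/10$.
On functions with mean zero on each index, it has norm at most $\lambda$.

Second, condition on at most two of $u,v,w,t$. Let $v'$ be another of the four
vertices, and let $\Phi$ be a function of the rest with
$0 \leq \Phi \leq 4r$. Then
\begin{equation} \label{eq:tail}
  \EE\bigl[\EE[\Phi \vert v']^2\bigr]
  \leq 8\,\EE[\Phi]^2 + 8r\lambda^2\,\EE[\Phi].
\end{equation}
Indeed, revealing the index of $v'$ at most doubles the probability of each
choice of the other indices, and so at most doubles the mean of $\Phi$. Once
all indices are known, revealing $v'$ changes the mean by at most
$\lambda\norm{\Phi}_2$ in $L^2$. Thus
$\norm{\EE[\Phi \vert v']}_2 \leq 2\EE[\Phi] + \lambda\sqrt{4r\EE[\Phi]}$,
which gives \eqref{eq:tail}.

The proof of Theorem~\ref{thm:stab} alternates two corrections. The first is
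local minimization, as in Kaufman, Kazhdan, and Lubotzky~\cite{KKL16}. The
second is averaging, as in Kazhdan's work on approximate
representations~\cite{Kaz82}; see also~\cite{DGLT20}.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
  We shall find a connection $U'$ with $\cE(U') \leq \cE(U)/4$ and
  $\norm{U'_{uv} - U_{uv}}_2 = O(\sqrt{r\cE(U)})$. Iterating gives a flat
  connection at distance $O(\sqrt{r\cE(U)})$ from $U$. By
  Lemma~\ref{lem:cone}(a), its lift to $\widetilde Y$ is $g_u^{-1}g_v$. The lift
  is $\Lambda$-invariant and $\widetilde Y$ is connected, so
  $\rho(\gamma) := g_{\gamma v}g_v^{-1}$ does not depend on $v$. It is therefore
  a homomorphism, as required.

  \emph{Step 1: vertices.} Let $\eta = 10^{-6}$, and put
  \[
    e(u) = \EE[c(u,v,w) \vert u], \qquad e^*(u) = \EE[c(v,w,t) \vert u].
  \]
  As long as some vertex has $e(u) > \eta + C_0e^*(u)$, replace the matrices
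  $U_{uv}$ at that vertex by the $g_v$ of Lemma~\ref{lem:cone}(b). This lowers
  the energy by more than $3\eta\pi(u)$, where $\pi(u)$ is the probability of
  $u$. So the process ends, and the altered edges have total probability at
  most $2\cE(U)/(3\eta)$. We have moved a distance $O(\sqrt{r\cE(U)})$.

  Rename the new connection $U$, and let $\cE$ be its energy. Now
  $e \leq \eta + C_0e^*$ at every vertex. Multiplying by $e$ and using the
  AM--GM inequality gives $e^2 \leq 2\eta e + C_0^2(e^*)^2$. By \eqref{eq:tail},
  \begin{equation} \label{eq:e2}
    \EE[e(u)^2] \leq 2\eta\cE + 8C_0^2(\cE + r\lambda^2)\cE.
  \end{equation}

  \emph{Step 2: edges.} Define
  \[
    M_{uv} = \EE[U_{ut}U_{tv} \vert u,v], \qquad
    \sigma(u,v) = \EE\bigl[\norm{U_{ut}U_{tv} - M_{uv}}^2 \big\vert u,v\bigr].
  \]
  Then $\EE[\sigma] + \EE\norm{U_{uv} - M_{uv}}^2 = \cE$. We claim that
  $\EE[\sigma^2]$ is much smaller than $\cE$. We have
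  \[
    \norm{U_{uw}U_{wv} - U_{ut}U_{tv}}^2 \leq 2c(u,w,t) + 2c(v,w,t).
  \]
  By \eqref{eq:tenth}, the mean of the left side given $(u,v)$ is at least
  $\sigma(u,v)$. So $\sigma(u,v) \leq 2\alpha(u,v) + 2\alpha(v,u)$, where
  $\alpha(u,v) = \EE[c(u,w,t) \vert u,v]$. Apply \eqref{eq:tail} conditionally
  on $u$, and then \eqref{eq:e2}. Since $\cE$ and $r\lambda^2$ are small,
  \begin{equation} \label{eq:sigma}
    \EE[\sigma^2] \leq 16\,\EE[\alpha^2]
    \leq 128\bigl(\EE[e(u)^2] + r\lambda^2\cE\bigr) \leq 300\eta\cE.
  \end{equation}

  Let $U'_{uv}$ be an orthogonal matrix nearest to $M_{uv}$. As
  $M_{vu} = M_{uv}^{\mathsf T}$, we can choose these to form a connection. We
  have $\norm{U'_{uv} - U_{uv}}_2 \leq 2\norm{M_{uv} - U_{uv}}_2 \leq 2\sqrt\cE$.
  If $s_1, \dots, s_r \in [0,1]$ are the singular values of $M_{uv}$, then
  \begin{equation} \label{eq:polar}
    \norm{U'_{uv} - M_{uv}} = \Bigl(\sum_i (1-s_i)^2\Bigr)^{1/2}
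    \leq \sum_i (1-s_i^2) = \sigma(u,v).
  \end{equation}

  To estimate the curvature of $U'$ on the triangle $uvw$, we average over the
  same vertex $t$ on all three edges. Put
  \[
    M_{uv}^w = \EE[U_{ut}U_{tv} \vert u,v,w], \qquad
    \sigma^w(u,v) = \EE\bigl[\norm{U_{ut}U_{tv} - M_{uv}}^2 \big\vert u,v,w\bigr].
  \]
  By \eqref{eq:tenth}, $\norm{M_{uv}^w - M_{uv}}_2 \leq \sqrt\cE/10$. By
  \eqref{eq:tail} and \eqref{eq:sigma},
  $\EE[\sigma^w(u,v)^2] \leq 2500\eta\cE$. The product of $U_{ut}U_{tv}$ and
  $U_{vt}U_{tw}$ is $U_{ut}U_{tw}$, and hence
  \[
    M_{uw}^v - M_{uv}^wM_{vw}^u
    = \EE\bigl[(U_{ut}U_{tv} - M_{uv}^w)(U_{vt}U_{tw} - M_{vw}^u)
    \big\vert u,v,w\bigr].
  \]
  The squared norm of the right side is at most $\sigma^w(u,v)\sigma^u(v,w)$,
  whose mean is at most $2500\eta\cE$. All the matrices $U'$ and $M^w$ have
  operator norm at most $1$. Together with \eqref{eq:sigma} and
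  \eqref{eq:polar}, this yields
  \[
    \sqrt{\cE(U')} \leq
    \Bigl(3\sqrt{300\eta} + \tfrac{3}{10} + \sqrt{2500\eta}\Bigr)\sqrt\cE
    \leq \tfrac12\sqrt\cE. \qedhere
  \]
\end{proof}

\section{Inverse theorem} \label{sec:inv}

We now prove Theorem~\ref{thm:inverse}. The edge set $E_{ij}$ is covered by
complete bipartite graphs. We show that $f_{ij}$ has large singular values on
these, and that the singular vectors fit together into an almost flat bundle.

Write $x = x_i$, $z = x_j$ and $h = f_{ij}$. Let $J_s$ be the set of types at
distance exactly $s$ from $a_i$ in the Coxeter diagram. Let
$y_s = x_{J_s}$ for $1 \leq s \leq 13$, and let $Y$ be the complex of
\S\ref{sec:stab}. Deleting $J_s$ from the diagram disconnects the types at
distance less than $s$ from those at distance more than $s$. So the link of
$y_s$ is a join, and we have the following Markov property: \emph{given $y_s$,
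the vertices with types at distance less than $s$ from $a_i$ are independent of
those with types at distance more than $s$.} The first group includes $x$. The
second includes all the other vertices of the clique, since the types are
separated.

Let $\zeta$ be a face which contains some $y_s$ and omits the types $a_i$ and
$a_j$. Given $\zeta$, the vertices $x$ and $z$ are independent, and uniform on
sets that we call $A_\zeta$ and $B_\zeta$. Give these sets the uniform
probability measure, and let $T_\zeta \colon L^2(B_\zeta) \to L^2(A_\zeta)$ be
the operator with kernel $h$. Let
$\mu_1(\zeta) \geq \mu_2(\zeta) \geq \cdots$ be its squared singular values,
padded with zeros. Their sum is at most $1$.

\begin{lemma} \label{lem:sample}
  Let $y = y_s$, and let $w = x_I$, where $I$ omits $a_i$ and $a_j$.
  \begin{enumerate}
  \item[(a)] If all types in $I$ are at distance more than $s$ from $a_i$, then
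    $A_{yw} = A_y$ and $\EE\norm{T_{yw}T_{yw}^* - T_yT_y^*}^2 \leq \lambda^2$.
  \item[(b)] If all types in $I$ are at distance less than $s$ from $a_i$, then
    $B_{yw} = B_y$ and $\EE\norm{T_{yw}^*T_{yw} - T_y^*T_y}^2 \leq \lambda^2$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In (a), the equality is the Markov property. Condition on $y$, and let
  $\Phi(z) = h(\cdot,z) \otimes h(\cdot,z) \in L^2(A_y \times A_y)$, a vector of
  norm at most $1$. The two operators have kernels $\EE[\Phi \vert w]$ and
  $\EE[\Phi]$, so Lemma~\ref{lem:mix}(a) applies. Part (b) is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
  \emph{Step 1: a common spectral gap.} Put $m_l = \EE[\mu_l(y_1)]$. Let $w$
  consist of the $k-2$ clique vertices other than $x$ and $z$. Given $y_1$ and
  $w$, the factors of $t_X(f)$ other than $h$ multiply to a function of $x$ times
  a function of $z$, both bounded by $1$. By Lemma~\ref{lem:sample}(a),
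  \[
    \e^2 \leq t_X(f)^2 \leq \EE[\mu_1(y_1w)] \leq m_1 + \lambda.
  \]

  Let $s < s'$. Lemma~\ref{lem:sample} compares $T_{y_sy_{s'}}$ with both
  $T_{y_s}$ and $T_{y_{s'}}$, so Weyl's inequality gives
  $\norm{\mu_l(y_s) - \mu_l(y_{s'})}_2 \leq 2\lambda$. Taking conditional
  expectations and using Lemma~\ref{lem:mix}(a), we get
  \begin{equation} \label{eq:conc}
    \norm{\mu_l(y_s) - m_l}_2 \leq 5\lambda \quad \text{for all } l \text{ and } s.
  \end{equation}
  At most $2/\e^2$ of the $m_l$ are at least $\e^2/2$, and
  $m_1 - \e^2/2 \geq \e^2/3$. So there is an $r$ with
  \[
    1 \leq r \leq 2/\e^2, \qquad m_r \geq \e^2/2, \qquad
    m_r - m_{r+1} \geq 3\theta, \quad \text{where } \theta = \e^4/18.
  \]
  Call a vertex $y$ of $Y$ \emph{good} if $\abs{\mu_l(y) - m_l} \leq \theta$ for
  $l = r, r+1$. By \eqref{eq:conc}, each $y_s$ is good with probability $1-o(1)$.

  For good $y$, let $\phi_y \colon A_y \to \RR^r$ have as its coordinates
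  orthonormal eigenfunctions of $T_yT_y^*$ for the top $r$ eigenvalues. The
  kernel of $T_yT_y^*$ is at most $1$ on the diagonal, and
  $\mu_r(y) \geq 4\e^2/9$. Therefore
  \begin{equation} \label{eq:bounded}
    \abs{\phi_y(x)} \leq \mu_r(y)^{-1/2} \leq 3/(2\e).
  \end{equation}
  For all other $y$, set $\phi_y = 0$.

  \emph{Step 2: the connection.} Let $\chi$ equal $0$ up to $m_{r+1} + \theta$,
  equal $1$ from $m_r - \theta$ on, and be linear in between. Let
  $\omega(t) = \chi(t)/t$, with $\omega(0) = 0$. Both functions have Lipschitz
  constant $L = O_\e(1)$. An $L$-Lipschitz function is also $L$-Lipschitz on
  self-adjoint operators in the Hilbert--Schmidt norm, as one sees by expanding
  in the two eigenbases.

  Let $P_\zeta$ be the kernel of
  $\chi(T_\zeta T_\zeta^*) = T_\zeta\,\omega(T_\zeta^*T_\zeta)\,T_\zeta^*$, so
  that
  \begin{equation} \label{eq:kernel}
    P_\zeta(x,x') =
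    \bigl\langle h(x,\cdot),\ \omega(T_\zeta^*T_\zeta)\,h(x',\cdot)
    \bigr\rangle_{L^2(B_\zeta)}.
  \end{equation}
  For good $y$ we have $P_y(x,x') = \ang{\phi_y(x),\phi_y(x')}$.

  Let $y = y_s$ and $y' = y_{s'}$ with $s<s'$. Then
  $A_y = A_{yy'} \subseteq A_{y'}$ and $B_{yy'} = B_{y'}$. The distance from
  $P_y$ to $P_{yy'}$ in $L^2(A_y \times A_y)$ is at most
  $L\norm{T_yT_y^* - T_{yy'}T_{yy'}^*}$. By \eqref{eq:kernel}, the kernels
  $P_{yy'}$ and $P_{y'}$ differ by at most
  $L\norm{T_{yy'}^*T_{yy'} - T_{y'}^*T_{y'}}$ at every point of
  $A_y \times A_y$. So Lemma~\ref{lem:sample} gives
  \begin{equation} \label{eq:P}
    \EE\norm{P_y - P_{y'}}_{L^2(A_y \times A_y)}^2 \leq 4L^2\lambda^2 = o(1).
  \end{equation}

  Choose $U_{yy'} \in O(r)$ to minimize
  $\norm{\phi_y - U_{yy'}\phi_{y'}}_{L^2(A_y)}$, and let
  $U_{y'y} = U_{yy'}^{-1}$. The functions $\phi_y$ and $\phi_{y'}$ define linear
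  maps $S, S' \colon \RR^r \to L^2(A_y)$ of norm $O_\e(1)$. When both vertices are
  good, $SS^*$ and $S'S'^*$ have kernels $P_y$ and $P_{y'}$. If $SS^* = S'S'^*$,
  then $S$ and $S'$ differ by an element of $O(r)$. The ranges of $S$ and $S'$
  span a space of dimension at most $2r$, so by compactness the approximate form
  of this statement holds uniformly. Thus \eqref{eq:bounded} and \eqref{eq:P}
  imply
  \begin{equation} \label{eq:match}
    \EE\abs{\phi_y(x) - U_{yy'}\phi_{y'}(x)}^2 = o(1).
  \end{equation}

  Let $y, y', y''$ have increasing indices. Three uses of \eqref{eq:match} give
  \[
    \EE\abs{(U_{yy'}U_{y'y''}U_{y''y} - I)\phi_y(x)}^2 = o(1).
  \]
  Given $(y,y',y'')$, the vertex $x$ is uniform on $A_y$. If $y$ is good, the
  coordinates of $\phi_y$ are orthonormal there, so the conditional expectation
  of the quantity above is exactly $c(y,y',y'')$. Hence $\cE(U) = o(1)$.

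  \emph{Step 3: gluing.} Take $\rho$ and $(g_y)$ from Theorem~\ref{thm:stab}, and
  put $\psi_s = g_{y_s}\phi_{y_s}(x)$. This is a $\rho$-equivariant function of
  $(x,y_s)$. By \eqref{eq:bounded} and \eqref{eq:match}, we have
  $\norm{\psi_1 - \psi_2}_2 = o(1)$. Let $u(x) = \EE[\psi_2 \vert x]$.
  Lemma~\ref{lem:mix}(a), applied conditionally on $x$, shows that
  $\EE[\psi_2 \vert x,y_1]$ is within $o(1)$ of $u(x)$ in $L^2$. Since $\psi_1$
  is a function of $(x,y_1)$, it follows that
  \[
    \norm{\psi_1 - u(x)}_2 = o(1).
  \]

  Next let $\xi = \EE[h(x,z)\psi_1 \vert y_1,z]$. Bessel's inequality gives
  $\abs{\xi} \leq 1$. If $y_1$ is good, then
  $\EE[\abs{\xi}^2 \vert y_1] = \mu_1(y_1) + \dots + \mu_r(y_1)$, and so
  $\EE\abs{\xi}^2 \geq \e^2 - o(1)$. In $L^2$, the vector $\xi$ is within $o(1)$ of
  $\EE[h(x,z)u(x) \vert y_1,z]$. By Lemma~\ref{lem:mix}(a), applied conditionally
  on $z$, the latter is within $o(1)$ of $\EE[h(x,z)u(x) \vert z]$. Therefore
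  $v(z) = \EE[\xi \vert z]$ satisfies $\norm{\xi - v(z)}_2 = o(1)$. We conclude
  that
  \[
    \EE[h(x,z)\ang{u(x),v(z)}] = \EE[h(x,z)\ang{\psi_1,\xi}] + o(1)
    = \EE\abs{\xi}^2 + o(1) \geq \e^2 - o(1).
  \]
  Both $u$ and $v$ are $\rho$-equivariant, with $\abs{u} \leq 3/(2\e)$ and
  $\abs{v} \leq 1$. So $\varphi = \frac{2\e}{3}\ang{u,v}$ is a flat function of
  rank $r$, and its correlation with $h$ is at least
  $2\e^3/3 - o(1) \geq \e^3/2$.
\end{proof}

\section{Dense model theorem} \label{sec:model}

Fix a cover $\hX$. The group $\hL$ may have low-dimensional representations of
its own, so we want to apply the inverse theorem on $X$ and not on $\hX$. For
this the dense model must be invariant under the deck group $\Lambda/\hL$.

Let $\cF$ be the convex hull of the functions $u_1(z_1) \cdots u_k(z_k)$ on
$\hV_1 \times \dots \times \hV_k$, where $u_i \colon \hV_i \to [-1,1]$. This
class is closed under multiplication and under averaging over the deck group.
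Convex hulls were used to combine these two properties by Zhao~\cite{Zha14}, in
the setting of abelian groups. Applying Lemma~\ref{lem:mix}(a) to $\hX$, one
vertex at a time, gives
\begin{equation} \label{eq:F}
  \abs{\EE[\varphi(x_1, \dots, x_k)] - \EE[\varphi(z_1, \dots, z_k)]}
  \leq k\lambda \quad \text{for all } \varphi \in \cF.
\end{equation}

\begin{lemma} \label{lem:model}
  For every $\delta > 0$ there is an $M$ such that the following holds. For
  every $f \colon E_{ij} \to [0,1]$, there is a deck-invariant function
  $\tf \colon \hV_i \times \hV_j \to [0,1]$ in $M\cF$ such that
  \begin{equation} \label{eq:weak}
    \bigl\lvert \EE[(f - \tf)(x_i,x_j)\,u(x_i)v(x_j)] \bigr\rvert \leq \delta
  \end{equation}
  for all $u \colon \hV_i \to [-1,1]$ and $v \colon \hV_j \to [-1,1]$. Moreover,
  $d_\square(f,\tf) \leq \delta + Mk\lambda$.
\end{lemma}

\begin{proof}
  We run the argument of Frieze and Kannan~\cite{FK99} on the edges of $\hX$.
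  Given partitions of $\hV_i$ and $\hV_j$, let $g$ be the step function whose
  value on a product of two parts is the mean of $f$ on the edges between them,
  or $0$ if there are none. Start with the trivial partitions. If $g$ violates
  \eqref{eq:weak}, then it does so for some $u$ and $v$ with values $\pm1$.
  Refining the partitions by $u$ and $v$ increases $\EE[g(x_i,x_j)^2]$ by more
  than $\delta^2$. So we reach a step function $g$ which satisfies
  \eqref{eq:weak} and has at most $M = 4^{\lceil \delta^{-2} \rceil}$ cells. In
  particular $g \in M\cF$.

  Let $\tf$ be the average of the translates of $g$ under the deck group. Since
  $f$ is invariant, each translate satisfies \eqref{eq:weak}, and hence so does
  $\tf$. The last claim follows by applying \eqref{eq:F} to
  $\tf 1_A 1_B \in M\cF$.
\end{proof}

\section{Proof of the counting lemma} \label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
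  Put $\beta = \e/k^2$ and $\delta = \beta^5/5$. Let $\tf_{ij}$ be the model of
  $f_{ij}$ given by Lemma~\ref{lem:model}. Then
  $d_\square(f_{ij},\tf_{ij}) \leq \delta + o(1)$, which proves (a).

  We turn to (b). Being invariant, $\tf_{ij}$ restricts to a function on the
  edges of $X$. Let $\ang{u,v}$ be a flat function of rank $r \leq 2/\beta^2$. By
  hypothesis, $u$ and $v$ are $\hL$-invariant, so their coordinates are functions
  on $\hV_i$ and $\hV_j$. By \eqref{eq:weak}, the correlation of
  $f_{ij} - \tf_{ij}$ with $\ang{u,v}$ is at most $r\delta < \beta^3/2$.
  Theorem~\ref{thm:inverse} now shows that replacing $f_{ij}$ by $\tf_{ij}$
  changes $t_X$ by less than $\beta$, whatever the other $[0,1]$-valued factors
  are. Hence
  \[
    \lvert t_X(f) - t_X(\tf) \rvert \leq \tbinom k2\beta.
  \]
  The product of the $\tf_{ij}$ lies in $M^{\binom k2}\cF$, so \eqref{eq:F} gives
  $t_X(\tf) = t(\tf) + o(1)$. Finally, the cut distance between the dense graphs
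  $\tf_{ij}$ and $g_{ij}$ is at most $d_\square(f_{ij},g_{ij}) + \delta + o(1)$.
  The dense counting lemma bounds $\lvert t(\tf) - t(g) \rvert$ by the sum of
  these distances. Since $\binom k2(\beta + \delta) \leq 3\e/5$, we obtain
  \eqref{eq:count}.

  For (c), let $\rho \colon \Lambda \to O(r)$ be nontrivial on $\hL$. As $\hL$ is
  normal, the vectors that it fixes form a $\Lambda$-invariant subspace. Passing
  to the orthogonal complement, which can only decrease $r$, we may assume that
  $\hL$ fixes no nonzero vector. The group $\Lambda$ acts freely on the vertices
  of $\cB$, so we can choose an orthonormal basis $e_1(x), \dots, e_r(x)$ of
  $\RR^r$ at each vertex with each $e_a$ equivariant. The flat functions
  $\varphi_{ab}(x,z) = \ang{e_a(x),e_b(z)}$ satisfy
  \[
    \sum_{a,b,c} \varphi_{ab}(x_1,x_2)\varphi_{bc}(x_2,x_3)\varphi_{ac}(x_1,x_3) = r.
  \]
  Fix $a,b,c$ for which the summand has mean at least $r^{-2}$. For signs with
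  $s_1s_2s_3 = -1$, put
  \[
    f_{12} = \frac{1 + s_1\varphi_{ab}}{2}, \qquad
    f_{23} = \frac{1 + s_2\varphi_{bc}}{2}, \qquad
    f_{13} = \frac{1 + s_3\varphi_{ac}}{2}.
  \]
  Let $g_{ij} = 1/2$ for these three pairs, and let $f_{ij} = g_{ij} = 1$ for all
  other pairs. Then $t(g) = 1/8$. The mean of $t_X(f)$ over the four choices of
  signs is at most $(1 - r^{-2})/8$, so one choice has
  $t_X(f) \leq t(g) - 1/(8r^2)$. For a set $A$ of vertices of $\hX$, the function
  $1_Ae_a$ is equivariant under $\hL$. The two parts of Lemma~\ref{lem:mix},
  applied to $\hX$, therefore give $d_\square(f_{ij},g_{ij}) \leq \lambda$.
\end{proof}

\section{Proof of the corollary} \label{sec:covers}

We use three classical results as black boxes.

\emph{Jordan's theorem.} A finite subgroup of $O(r)$ has an abelian normal
subgroup of index at most some $J(r)$.

\emph{Superrigidity}~\cite[Chapters VIII and IX]{Mar91}. Let $\Lambda$ be a
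cocompact lattice in $G(K)$, where $G$ has $K$-rank at least $2$. If $K$ has
positive characteristic, or if $\dim G > r^2$, then every homomorphism
$\Lambda \to O(r)$ has finite image.

\emph{The congruence subgroup property.} Let $L$ be an orthogonal sum of at least
two copies of the $E_8$ lattice, let $G = \operatorname{Spin}(L)$, and let $p$ be
an odd prime. The group $G$ is split over every $\ZZ_\ell$, and $G(\RR)$ is
compact, so $\Lambda_0 = G(\ZZ[1/p])$ is a cocompact lattice in $G(\QQ_p)$. The
profinite completion of $\Lambda_0$ is $\prod_{\ell \neq p} G(\ZZ_\ell)$. This
combines strong approximation, Kneser's theorem that the congruence kernel is
central~\cite{Kne79}, and the vanishing of the metaplectic kernel~\cite{PR96}.

\begin{proof}[Proof of Corollary~\ref{cor:covers}(a)]
  Let $r = \lfloor 2k^4/\e^2 \rfloor$. Since $\dim G > n^2$, every homomorphism
  $\rho \colon \Lambda \to O(r)$ has finite image. Let $\Lambda_1$ be the
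  intersection of all subgroups of $\Lambda$ of index at most $J(r)$. It has
  finite index, because $\Lambda$ is finitely generated. By Jordan's theorem,
  $\rho(\Lambda_1)$ is abelian. The commutator subgroup $\hL$ of $\Lambda_1$ has
  finite index by Kazhdan's property (T). It is normal in $\Lambda$, and every
  $\rho$ is trivial on it. Now apply Theorem~\ref{thm:count}(b).
\end{proof}

For part (b) we use the congruence subgroup property, as in \cite{CL23,DDL24}.
Those lattices were only required to have no small finite quotients. We must also
exclude all abelian quotients, while keeping the action on $\cB$ free. We do this
by imposing conditions at three different primes.

\begin{proof}[Proof of Corollary~\ref{cor:covers}(b)]
  Let $r = \lfloor 2k^4/\e^2 \rfloor$, and let $n$ be a multiple of $156$ which is
  large in terms of $r$ and $k$. Take $L = E_8^{n/4}$, of rank $2n$, and $p = q$.
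  The building of $G(\QQ_p)$ has type $\widetilde D_n$, so it has $k$ separated
  types. Given $R \geq 4$, we shall find a subgroup $\Lambda' \leq \Lambda_0$ of
  finite index with two properties: it has no nontrivial homomorphism to $O(r)$,
  and each of its elements with nontrivial image in $\operatorname{SO}(L)$ moves
  every vertex to distance at least $R$. The other elements are central and act
  trivially on $\cB$. The size of $\Lambda'\backslash\cB$ tends to infinity with
  $R$, so Theorem~\ref{thm:count}(b) will complete the proof.

  \emph{The subgroup.} Choose distinct primes $\ell_1, \ell_2, \ell_3$, large in
  terms of $n$, $p$ and $R$. For odd $d < \ell$, the module
  $W_d = \operatorname{Sym}^{d-1}(\FF_\ell^2)$ of
  $\operatorname{PSL}_2(\FF_\ell)$ is absolutely irreducible and carries an
  invariant nondegenerate quadratic form. Consider
  \begin{align*}
    S_1 &= \operatorname{PSL}_2(\FF_{\ell_1})^{2n/3}
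    && \text{acting on } W_3^{\oplus 2n/3}, \\
    S_2 &= \operatorname{PSL}_2(\FF_{\ell_2})
    && \text{acting on } W_{2n-1} \oplus W_1, \\
    S_3 &= \operatorname{PSL}_2(\FF_{\ell_3})^{2n/13}
    && \text{acting on } W_{13}^{\oplus 2n/13},
  \end{align*}
  where each factor of $S_1$ or $S_3$ acts on its own summand. Rescaling the form
  on one summand adjusts the discriminant, so we may identify the $i$th space with
  $L/\ell_iL$. The summands are pairwise non-isomorphic. Hence every
  $S_i$-invariant bilinear form is symmetric, and there is no nonzero invariant
  linear functional on $\bigwedge^2(L/\ell_iL)$.

  Being perfect, $S_i$ lies in the image of $G(\FF_{\ell_i})$. The commutator
  subgroup $\widetilde S_i$ of its preimage is a perfect central extension of
  $S_i$. Let $H_{\ell_i}$ be the preimage of $\widetilde S_i$ in
  $G(\ZZ_{\ell_i})$, and let $H_\ell = G(\ZZ_\ell)$ for all other $\ell \neq p$.
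  Put $\Lambda' = \Lambda_0 \cap \prod_\ell H_\ell$. Its profinite completion is
  $\prod_\ell H_\ell$.

  \emph{Representations.} A finite simple quotient $T$ of $\Lambda'$ is a quotient
  of some $H_\ell$. The Chevalley group $G(\ZZ_\ell)$ is perfect, and its only
  finite simple quotient is $\operatorname{P\Omega}^+_{2n}(\FF_\ell)$. Now let
  $\ell = \ell_i$, and let $N$ be the kernel of reduction modulo $\ell$, a
  pro-$\ell$ group. If $N$ has nontrivial image in $T$, then $T = \ZZ/\ell\ZZ$. We
  would then get a nonzero $S_i$-invariant functional on
  $N/N^\ell \cong \bigwedge^2(L/\ell L)$, which is impossible. So $T$ is a
  quotient of $\widetilde S_i$, and $T = \operatorname{PSL}_2(\FF_\ell)$.

  Thus every nontrivial finite quotient of $\Lambda'$ is nonabelian and has order
  greater than $J(r)$. By superrigidity and Jordan's theorem, every homomorphism
  $\Lambda' \to O(r)$ is trivial.

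  \emph{Displacement.} As $\Lambda_0$ is discrete and cocompact, its elements that
  move some vertex to distance less than $R$ fall into finitely many conjugacy
  classes. Let $\gamma \neq 1$ be the image in $\operatorname{SO}(L)$ of such an
  element. It is diagonalizable, since the form is definite. Because the $\ell_i$
  are large, the algebraic multiplicity of the eigenvalue $1$ of each of $\gamma$,
  $\gamma^2$, $\gamma^3$ is unchanged by reduction modulo $\ell_i$. Suppose that
  $\gamma$ reduces into $S_i$ for all three $i$.

  From $S_1$, the eigenvalue $1$ of $\gamma$ has multiplicity at least $2n/3$.
  From $S_2$, the eigenvalues modulo $\ell_2$ are $1$ and the $t^j$ with
  $\abs{j} \leq n-1$, for some $t$ of finite order $s$. The multiplicity of $1$ is
  then $2 + 2\lfloor (n-1)/s \rfloor$, which forces $s \leq 3$. So
  $\gamma^s = 1$, and $s \in \{2,3\}$ since $\gamma \neq 1$. In particular the
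  trace of $\gamma$ is an integer of absolute value at most $2n$. As $s$ divides
  $n$, it is $0$ modulo $\ell_2$, and so it is $0$. On the other hand, an element
  of $\operatorname{PSL}_2(\FF_{\ell_3})$ of order $1$, $2$ or $3$ has trace $13$
  or $1$ on $W_{13}$. So the trace of $\gamma$ is congruent modulo $\ell_3$ to an
  integer between $1$ and $2n$. This is a contradiction, and $\Lambda'$ has the
  required displacement.
\end{proof}

\begin{example} \label{ex:circle}
  The degree of the cover in Corollary~\ref{cor:covers}(a) cannot be bounded in
  terms of $k$, $\e$ and $\cB$. For a large prime $\ell$, the principal congruence
  subgroup of level $\ell$ in $\Lambda_0$ defines a quotient, and it maps onto the
  cyclic group of order $\ell$ in $O(2)$. This homomorphism is nontrivial on every
  subgroup of index less than $\ell$. By Theorem~\ref{thm:count}(c), if
  $\e < 1/32$ and $q$ is large, then \eqref{eq:count} fails in every cover of
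  degree less than $\ell$.
\end{example}

\end{document}
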